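\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}{\operatorname*{avg}}
\newcommand{\E}{\mathcal E}
\newcommand{\Co}{\mathcal C}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\title{Poincar\'e--Lelong inequality via the Monge--Amp\`ere energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M^n$ be a complete K\"ahler manifold with nonnegative Ricci curvature, and let $V(r)$ be the volume of a ball of radius $r$. We construct a controlled solution of $dd^cf\ge\rho-C(n)r^{2n-2}V(r)^{-1}\omega$, where $\rho$ is the Ricci form. The same construction bounds from below the volume of all compact subvarieties through almost every point. Thus volume growth faster than $r^{2n-2}$ makes $K_M+\epsilon\omega$ pseudoeffective for all $\epsilon>0$, and excludes compact subvarieties through a general point. The exponent is sharp. Nothing is assumed about bisectional curvature, curvature decay, collapsing or the K\"ahler class.
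\end{abstract}
\maketitle

\section{Introduction}

The Poincar\'e--Lelong equation $dd^cu=\rho$ turns the Ricci form $\rho$ of a K\"ahler manifold $(M^n,\omega)$ into a function. Mok, Siu and Yau \cite{MSY} solved it under nonnegative bisectional curvature, maximal volume growth and quadratic curvature decay. These hypotheses were relaxed in \cite{NST,NT03}, and then by Ni and Tam \cite{NT} as follows.

\begin{thm}[Ni--Tam]
Let $M$ be a complete noncompact K\"ahler manifold whose Ricci curvature and quadratic orthogonal bisectional curvature are nonnegative. A smooth closed real $(1,1)$-form $\alpha$ with $\int_0^\infty\big(\av_{B_o(r)}|\alpha|\big)dr<\infty$ can be written as $dd^cu$.
\end{thm}

These results need decay, and they rest on the Bochner formula for $(1,1)$-forms, which involves the full curvature tensor. If only $\Ric\ge0$ is known, the equation may have no solution, as $\mathbb P^1\times\C^{n-1}$ shows. Its natural substitute is the \emph{Poincar\'e--Lelong inequality}
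\[
dd^cf\ge\rho-\epsilon\omega ,
\]
where $f$ is quasi-plurisubharmonic. It says that $K_M$, twisted by a multiple of $\omega$, is pseudoeffective. On a compact manifold it is solvable for all $\epsilon>0$ exactly when $M$ is not uniruled \cite{BDPP,Ou}. We show that under $\Ric\ge0$ the volume $V_o(r)$ of a single ball $B_o(r)$ produces a solution, and that it also bounds the size of subvarieties.

\begin{thm}\label{main}
There are constants $c,C>0$ depending only on $n$ with the following property. Let $M^n$ be a complete K\"ahler manifold with $\Ric\ge0$, let $o\in M$ and $r>0$, and put $\lambda=c\,r^{2-2n}V_o(r)$.
\begin{itemize}
\item[(a)] There is a quasi-plurisubharmonic function $f\le0$ on $M$ with
\begin{equation}\label{PL}
dd^cf\ge\rho-\frac{n+1}{\lambda}\,\omega,\qquad \sup_{B_o(r)}f\ge-\frac{Cr^2}{\lambda}.
\end{equation}
\item[(b)] For almost every $x\in M$, each compact irreducible subvariety $Y\ni x$ of dimension $k\ge1$ satisfies $\int_Y\omega^k\ge(\pi\lambda)^k$.
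\end{itemize}
\end{thm}

\begin{cor}\label{growth}
Suppose that $\Ric\ge0$ and $\limsup_{r\to\infty}r^{2-2n}V_o(r)=\infty$. Then for each $\epsilon>0$ the Poincar\'e--Lelong inequality has a solution $f\le0$, and almost every point of $M$ lies on no compact subvariety of positive dimension. In particular, a uniruled complete K\"ahler manifold with $\Ric\ge0$ satisfies $V_o(r)=O(r^{2n-2})$.
\end{cor}

Products $\mathbb P^1\times\C^{n-1}$, with spheres of any size, show that $\lambda$ has the optimal order in both (a) and (b), and that the exponent $2n-2$ cannot be lowered. Section 6 gives a version for $\Ric\ge-1$. On closed manifolds it bounds $c_1^k\cdot[\omega]^{n-k}$ in every degree $k$ in terms of diameter and volume.

The closest earlier results under a Ricci lower bound concern the trace of $\rho$ on noncollapsed balls. Liu and Sz\'ekelyhidi \cite{LS} bounded its integral for polarized manifolds, and Jiang and Liu \cite{JL} removed the polarization. Inequality \eqref{PL} is an inequality of currents, so it controls $\rho$ in every complex direction, and it allows collapse. The growth rate $r^{2n-2}$ is also the one in Gromov's conjecture on uniformly positive scalar curvature, proved in \cite{An,Ge,KZ}. Corollary \ref{growth} derives it from a complex-analytic hypothesis, which Ricci-flat fibrations also satisfy. Little global structure can be expected in general, since Liu and Zhu \cite{LZ} found complete K\"ahler manifolds with $\Ric>0$ that have no compactification.

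Our method imitates a classical argument. If $\omega$ polarizes $M$ and high powers of the polarization generate many jets at one point, then the Wronskian of these jets is a section of a twisted pluricanonical bundle. We have no line bundle. In place of the Wronskian we use the Monge--Amp\`ere energy needed to push an $\omega$-plurisubharmonic function down near a moving point. In place of jets we use what we call wells. The energy, and its behavior along holomorphic discs, come from the compact theory \cite{BB,BBGZ}. Concentrating Monge--Amp\`ere mass to replace sections is an idea of Demailly \cite{D93}, and the use of very general points follows Ein, K\"uchle and Lazarsfeld \cite{EKL}. The choice of scales adapts the rescaling argument of Kapovitch and Wilking \cite{KW}, and the holomorphic charts are those of \cite{LS}.

\section{A general method of solving the Poincar\'e--Lelong inequality}

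We write $dd^c=\frac{\sqrt{-1}}2\partial\bar\partial$, $\omega=\frac{\sqrt{-1}}2g_{i\bar j}dz^i\wedge d\bar z^j$ and $\rho=-dd^c\log\det(g_{i\bar j})$. Thus $[\rho]=\pi c_1(M)$, and $\Ric\ge-1$ means $\rho\ge-\omega/2$. For a bounded $\omega$-plurisubharmonic ($\omega$-psh) function $u$, put $\omega_u=\omega+dd^cu$ and $\MA(u)=\pi^{-n}\omega_u^n$. In $\C^n$ the measure $\MA(0)$ gives mass $r^{2n}$ to a ball of radius $r$. We write $d_x$ for the distance from $x$ and $\av$ for a mean value. Local pluripotential theory \cite{BT,Dbook} is used freely.

In Sections 2--5, $M$ is connected and complete, and
\begin{equation}\tag{H}
\Ric\ge-1,\qquad V_o(R)\ \text{grows at most polynomially}.
\end{equation}
The growth condition serves only to justify integration by parts. Unless stated otherwise, $c$ and $C$ depend only on $n$.

For a bounded upper semicontinuous function $h$, let $Ph$ be the largest $\omega$-psh function below $h$. An \emph{obstacle} is a continuous, compactly supported function $\Psi\le0$. Let $\E$ be the set of $\omega$-psh functions $u$ with $P\Psi\le u\le0$ for some obstacle $\Psi$. It is closed under maxima and convex combinations.

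The next theorem reduces the inequality to a concentration property at one point.

\begin{thm}\label{method}
Let $0<\lambda\le1\le K$ and $x\in M$. Suppose that there are $t_j\to\infty$, $u_j\in\E$ and Borel sets $U_j$ such that
\begin{itemize}
\item[(a)] $e^{t_j}d_x^2\le K$ and $u_j\ge-\lambda t_j-K$ on $U_j$;
\item[(b)] $\MA(u_j)(U_j)\ge(1-1/t_j)\lambda^n$.
\end{itemize}
Then there is a quasi-psh function $f\le0$ with $dd^cf\ge\rho-\frac{n+1}\lambda\omega$ and $f(x)\ge-CK/\lambda$.
\end{thm}

The constant $n+1$ is sharp, as $\mathbb P^n$ with $\lambda=1$ shows. Four lemmas precede the proof.

\begin{lma}\label{contact}
{\rm(i)} If $u$ is bounded and $\omega$-psh, $F$ is smooth and $u\le F$, then $\MA(u)\le(1+\Delta F/4n)^n\MA(0)$ on $\{u=F\}$.

{\rm(ii)} Let $h$ be bounded and continuous, or let $h=u+\chi\psi$, where $u$ is bounded and $\omega$-psh, $\chi\ge0$ is a test function, and $\psi$ is bounded and psh near its support. Then $\MA(Ph)$ is concentrated on $\{Ph=h\}$.
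\end{lma}

\begin{proof}
(i) We have $\omega_F\ge0$ on $\{u=F\}$, so for $\eta>0$ both $u$ and $F$ are $(1+\eta)\omega$-psh near this set. Demailly's inequality for $F=\max(u,F)$ gives $(\eta\omega+\omega_u)^n\le(\eta\omega+\omega_F)^n$ on $\{u=F\}$. Let $\eta\to0$ and use the arithmetic--geometric mean inequality.

(ii) For continuous $h$ this is balayage. Otherwise take continuous $h_k\downarrow h$, so that $Ph_k\downarrow Ph$. Almost everywhere for $\MA(Ph_k)$ we have $0\le h-Ph\le Ph_k-Ph$. The Bedford--Taylor convergence theorem gives $(h-Ph)\MA(Ph)=0$.
\end{proof}

The energy of $u\in\E$ is $E(u)=\frac1{(n+1)\pi^n}\sum_{j=0}^n\int_Mu\,\omega_u^j\wedge\omega^{n-j}$.

\begin{lma}\label{energy}
Fix an obstacle $\Psi_0$. Let $u_0=P\Psi_0$, and let $\mathcal I$ be the set of $\omega$-psh functions between $u_0$ and $0$. Then $E$ is bounded on $\mathcal I$, and there is $m<\infty$ such that for all $u,v\in\mathcal I$,
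\begin{gather}
\int(v-u)\MA(v)\le E(v)-E(u)\le\int(v-u)\MA(u),\label{conc}\\
\int_{\{u<v\}}\MA(v)\le\int_{\{u<v\}}\MA(u),\label{comp}\\
E(v)\ge E(u)-m\sup(u-v)_+.\label{lip}
\end{gather}
\end{lma}

\begin{proof}
In this proof and the next, constants may depend on $M$ and $A=\sup|u_0|$, but not on $R$. Let $T$ denote any product of $n-1$ currents $\omega_v$ with $v\in\mathcal I$. Since $dd^c(v+A)^2\ge2dv\wedge d^cv-2A\omega$, integration by parts gives, for test functions $\chi$,
\[
\int\chi^2(\omega_v+dv\wedge d^cv)\wedge T\le C\int(\chi^2+|\nabla\chi|^2)\,\omega\wedge T .
\]
By induction and (H), the masses of these measures on balls grow polynomially, uniformly on $\mathcal I$. Take a smooth $b\ge0$ with $|b-d_o|\le2$ and $|\nabla b|\le2$, and put $\varrho=(1+b/R)^{-N}$ with $N$ fixed and large. Then we may integrate by parts against $\varrho^2$, and $d\varrho\wedge d^c\varrho\le CR^{-2}\varrho^2\omega$. Let
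\[
K_R=\sup_{v,T}\int\varrho^2(-u_0)\,\omega_v\wedge T<\infty .
\]
For large $R$,
\[
\int\varrho^2dv\wedge d^cv\wedge T\le2\int\varrho^2(-v)\,\omega_v\wedge T+4\int v^2d\varrho\wedge d^c\varrho\wedge T\le3K_R .
\]
Let $\varphi=\gamma(v_1-v_2)$, where $v_1,v_2\in\mathcal I$ and $\gamma$ is smooth with $\gamma(0)=0$. Then $|\varphi|\le C_\gamma|u_0|$, and the Schwarz inequality yields
\begin{equation}\label{ibp}
\Big|\int\varrho^2\varphi\,dd^cv\wedge T+\int\varrho^2d\varphi\wedge d^cv\wedge T\Big|\le C_\gamma K_R/R .
\end{equation}
Using \eqref{ibp} and $0\le-v\le-u_0$, we get
\begin{align*}
\int\varrho^2(-u_0)\,\omega_v\wedge T&\le\int\varrho^2(-u_0)(\omega+\omega_{u_0})\wedge T+CK_R/R\\
&\le2\int\varrho^2(-u_0)\,\omega_{u_0}\wedge T+CK_R/R .
\end{align*}
Replacing the $n$ factors in turn gives $K_R\le2^n\int(-u_0)\omega_{u_0}^n+CK_R/R$. The integral is finite by Lemma \ref{contact}(ii). Hence $K_R$ stays bounded as $R\to\infty$. So $E$ is bounded on $\mathcal I$, and \eqref{ibp} becomes an exact formula for integration by parts.

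As in the compact case, $E(v)-E(u)$ is now the mean of the numbers $\pi^{-n}\int(v-u)\omega_u^j\wedge\omega_v^{n-j}$, and these increase with $j$. This is \eqref{conc}. For nondecreasing $\gamma$ we also get $\int\gamma(v-u)(\omega_u^n-\omega_v^n)\ge0$. Letting $\gamma\uparrow1_{(0,\infty)}$ proves \eqref{comp}.

Finally, $u_1=P(2\Psi_0)\le2u_0$, so $\{v<0\}\subset\{u_1<v\}$. By \eqref{comp}, $\MA(v)(\{v<0\})\le m:=\MA(u_1)(\{u_1<0\})<\infty$. Now \eqref{lip} follows from \eqref{conc}.
\end{proof}

\begin{lma}\label{disc}
Let $D\subset\C$ be a disc centered at $0$. Let $\Psi_w$, $w\in\partial D$, be a continuous family of obstacles supported in a fixed compact set. There is an $\omega$-psh function $\Phi\le0$ on $D\times M$, with upper boundary limits at most $\Psi_w$, such that for all $u\in\E$,
\[
\av_{\partial D}E(P\Psi_w)\le E(u)+\int(\Phi_0-u)\MA(u),\qquad \Phi_w:=\Phi(w,\cdot).
\]
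\end{lma}

\begin{proof}
Let $\Phi$ be the envelope of the $\omega$-psh functions that are bounded above and have upper boundary limits at most $\Psi_w$. Each competitor lies below the Poisson integral of $\Psi_w$ in $w$. So $\Phi$ is a competitor, $\Phi\le0$, and $\omega_\Phi^{n+1}=0$ by balayage. Also $\Phi_w\ge P(\min_{w'}\Psi_{w'})$, so Lemma \ref{energy} applies uniformly to the slices.

Fix $w_0\in\partial D$. If $H$ is harmonic with boundary values $-\sup|\Psi_w-\Psi_{w_0}|$, then $P\Psi_{w_0}+H(w)$ is a competitor. By \eqref{lip},
\begin{equation}\label{bdry}
\liminf_{w\to w_0}E(\Phi_w)\ge E(P\Psi_{w_0}).
\end{equation}

We claim that $E(\Phi_w)$ is weakly harmonic. Let $\zeta$ and $\chi\ge0$ be test functions on $D$, with $\chi=1$ on the support of $\zeta$. With $\varrho$ as above, put $\varsigma=\chi\varrho$, $T_j=\omega_\Phi^j\wedge\omega^{n-j}$ and
\[
H_j=\int\varsigma^2(-\Phi)\,\omega\wedge T_j,\qquad I_j=\int\varsigma^2d\Phi\wedge d^c\Phi\wedge T_j,\qquad M_j=\int\varsigma^2\omega\wedge T_j,
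\]
for $0\le j\le n$, with $H_{n+1}=0$. These are finite, as before. Terms of the form $(-\Phi)\,dw\wedge d\bar w\wedge T_j$ are controlled by the energies of the slices. Hence
\[
H_j+\tfrac12I_j\le H_{j+1}+2\int\Phi^2d\varsigma\wedge d^c\varsigma\wedge T_j\le H_{j+1}+C+CR^{-2}H_j .
\]
By downward induction, $H_j$ and $I_j$ are bounded as $R\to\infty$. For $\zeta'=\chi^2$ or $\zeta'=\zeta$, Stokes' theorem and the Schwarz inequality give
\[
\Big|\int\varrho^2\zeta'\,dd^c\Phi\wedge T_j-\int\varrho^2\Phi\,dd^c\zeta'\wedge T_j\Big|\le CR^{-1}\big(M_j^{1/2}I_j^{1/2}+H_j^{1/2}\big).
\]
With $\zeta'=\chi^2$ this gives $M_{j+1}\le M_j+C+CM_j^{1/2}$. Since $M_0=0$, all $M_j$ are bounded. Now take $\zeta'=\zeta$, sum over $j$, and note that $\sum_jdd^c\Phi\wedge T_j=\omega_\Phi^{n+1}-\omega^{n+1}=0$. Letting $R\to\infty$ gives $\int_DE(\Phi_w)\,dd^c\zeta=0$.

So $E(\Phi_w)$ agrees almost everywhere with a bounded harmonic function $e$, and $e(0)\ge\av_{\partial D}E(P\Psi_w)$ by \eqref{bdry}. On the other hand, $E(\Phi_w)\le E(u)+\int(\Phi_w-u)\MA(u)$ by \eqref{conc}. Let $w\to0$, and use upper semicontinuity and Fatou's lemma.
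\end{proof}

Define the \emph{cost} of an obstacle by $\Co(\Psi)=-E(P\Psi)$. Let $\mu_\Psi$ be the restriction of $\MA(P\Psi)$ to $\{P\Psi<0\}$. It is concentrated on $\{P\Psi=\Psi<0\}$, so \eqref{conc} gives
\begin{equation}\label{sub}
\Co(\Psi')\ge\Co(\Psi)+\int(\Psi-\Psi')\,d\mu_\Psi .
\end{equation}
For $y\in M$ and $t\ge0$, let $\Psi_{y,t}=\min(0,e^td_y^2-\lambda t)$, with cost $\Co(y,t)$ and measure $\mu_{y,t}$. By \eqref{lip}, $\Co(y,t)$ is continuous. Put
\[
G(y,t)=\Co(y,t)-\frac{\lambda^{n+1}}{n+1}\int_0^t(1+C_0e^{-s/3})\,ds .
\]
Let $\mu_0$ be the measure $n!\pi^{-n}d\xi$ on the ball $\{|\xi|^2<\lambda\}\subset\C^n$. It has mass $\lambda^n$, and $\int\xi^i\bar\xi^jd\mu_0=\frac{\lambda^{n+1}}{n+1}\delta_{ij}$.

\begin{lma}\label{mono}
For a suitable $C_0(n)$, the function $G$ is nonincreasing in $t$, and hence $G\le0$.

Suppose that $y_j$ stay in a compact set, $t_j\to\infty$, $\epsilon_j\to0$, and $G(y_j,s)\le G(y_j,t_j)+\epsilon_j(t_j-s)$ for $t_j-1\le s\le t_j$. Then, in the coordinates $\xi=e^{t_j/2}\exp_{y_j}^{-1}$,
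\begin{equation}\label{full}
\int(1+|\xi|^2)\,d|\mu_{y_j,t_j}-\mu_0|\to0 .
\end{equation}
\end{lma}

\begin{proof}
On $B_y(2)$, Laplacian comparison gives $\Delta d_y^2\le4n(1+Cd_y)$. Approximate $d_y^2$ uniformly by smooth functions satisfying this up to an error tending to zero \cite{GW}. The corresponding envelopes converge uniformly. On the support of $\Psi_{y,t}$ we have $d_y^2\le te^{-t}$. So Lemma \ref{contact} gives
\begin{equation}\label{dens}
\mu_{y,t}\le(1+Ce^{-t/3})\,e^{nt}\MA(0).
\end{equation}
Together with Bishop's inequality, this shows that
\[
\int(\lambda-e^td_y^2)\,d\mu_{y,t}\le\int_0^\lambda\mu_{y,t}(\{e^td_y^2<s\})\,ds\le(1+C_0e^{-t/3})\frac{\lambda^{n+1}}{n+1}.
\]
By \eqref{sub}, for $s<t$,
\[
\Co(y,t)-\Co(y,s)\le\int\big(\lambda(t-s)-(e^t-e^s)d_y^2\big)\,d\mu_{y,t}.
\]
So the upper left derivative of $G$ in $t$ is nonpositive, which proves the first claim.

Under the hypothesis of the second claim, the same inequality gives
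\[
\int(\lambda-|\xi|^2)\,d\mu_{y_j,t_j}\ge\frac{\lambda^{n+1}}{n+1}-\epsilon_j=\int(\lambda-|\xi|^2)\,d\mu_0-\epsilon_j .
\]
By \eqref{dens}, $\mu_{y_j,t_j}\le(1+o(1))n!\pi^{-n}d\xi$. Hence $\int\big|\lambda-|\xi|^2\big|\,d|\mu_{y_j,t_j}-\mu_0|\to0$. The density bound takes care of a neighborhood of the sphere $|\xi|^2=\lambda$, and \eqref{full} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{method}]
Let $G_\infty=\lim_{t\to\infty}G(\cdot,t)$. It is upper semicontinuous and nonpositive. We show that $f=(n+1)\lambda^{-n-1}G_\infty$ has the required properties.

\emph{The value at $x$.} Take $t=t_j$ large, and put $\Psi^A=\min(0,e^td_x^2-A)$. For $2K\le A\le\lambda t$, let $\theta=(A-2K)/(\lambda t+K)$. By (a), $P\Psi^A\le K-A<\theta u_j$ on $U_j$. So \eqref{comp} and (b) give
\[
\mu_{\Psi^A}(M)\ge\MA(\theta u_j)(U_j)\ge\theta^n(1-1/t)\lambda^n .
\]
By \eqref{sub}, $\Co(\Psi^{A'})-\Co(\Psi^A)\ge(A'-A)\mu_{\Psi^A}(M)$ for $A'>A$. Integrating in $A$,
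\[
\Co(x,t)\ge\Big(1-\frac1t\Big)\frac{\lambda^n(\lambda t-2K)^{n+1}}{(n+1)(\lambda t+K)^n}\ge\frac{\lambda^{n+1}t}{n+1}-CK\lambda^n .
\]
Therefore $G_\infty(x)\ge-CK\lambda^n$.

\emph{The inequality.} By the viscosity characterization of psh functions \cite[\S1]{EGZ}, it suffices to prove the following. If $F$ is smooth and $G_\infty-F$ has a finite strict local maximum at $y_\infty$, then
\begin{equation}\label{visc}
dd^cF\ge\frac{\lambda^{n+1}}{n+1}\rho-\lambda^n\omega\quad\text{at }y_\infty .
\end{equation}
For large $L$, maximize $G(y,t)-F(y)-(t-L)^2/L$ over $t\ge0$ and $y$ in a small closed ball about $y_\infty$. Since $G_\infty\le G\le0$, a maximum point $(y,t)$ has $|t-L|=O(\sqrt L)$. Since $G\downarrow G_\infty$, we have $y\to y_\infty$ as $L\to\infty$. Thus \eqref{full} holds for $\mu=\mu_{y,t}$ as $L\to\infty$.

Take holomorphic normal coordinates $z$ at $y$ and a unit vector $e$. Apply Lemma \ref{disc} on $D=\{|w|<\sigma\}$, with $\Psi_w=\Psi_{we,t}$ and $u=P\Psi_{y,t}$. Since $\Phi_0\le0$, we get
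\[
\av_{\partial D}F(we)-F(0)\ge\av_{\partial D}\Co(we,t)-\Co(y,t)\ge\int(u-\Phi_0)\,d\mu .
\]
The support of $\mu$ shrinks to $y_\infty$ as $L\to\infty$, so $Q(w,z)=d^2(we,z+we)$ is smooth there. For $\mu$-almost every $z$ we have $u(z)=e^tQ(0,z)-\lambda t$. The sub-mean value inequality for $\Phi$ on the disc $w\mapsto(w,z+we)$ gives
\[
\Phi_0(z)\le\av_{\partial D}\big(e^tQ(w,z)-\lambda t\big)+\sigma^2g_{e\bar e}(z)+O(\sigma^3).
\]
Divide by $\sigma^2$ and let $\sigma\to0$. This yields
\[
F_{e\bar e}(y)\ge-\int\big(e^tQ_{w\bar w}(0,z)+g_{e\bar e}(z)\big)\,d\mu .
\]
Now $Q_{w\bar w}(0,z)=\partial_e\partial_{\bar e}g_{i\bar j}(0)z^i\bar z^j+O(|z|^3)$, and $\sum_i\partial_e\partial_{\bar e}g_{i\bar i}(0)=-\rho_{e\bar e}$. By \eqref{full}, the right side equals $\frac{\lambda^{n+1}}{n+1}\rho_{e\bar e}-\lambda^n+o(1)$ as $L\to\infty$. This proves \eqref{visc}.
\end{proof}

It remains to verify (a) and (b) with $\lambda$ comparable to $V_o(1)$ or larger. This occupies the next two sections.

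\section{Construction of wells: preliminary results}

Let $z$ be a holomorphic chart defined near the closure of $\B=\{|z|<4\}$, and let $\omega=dd^c\phi$ there. Let $q$ be one of the two \emph{profiles} $|z|^2$ and $\log^+|z|^2$. A bounded $\omega$-psh function $u\le0$ on $M$ is a \emph{well} of slope $\lambda$, level $a$ and error $\eta$ if
\begin{equation}\label{well}
a+\lambda q+\psi\le u+\phi\le a+\lambda q\quad\text{on }\B
\end{equation}
for some psh function $\psi\le0$ with $\|\psi\|_{L^1(\B)}\le\eta\lambda$. The term $\psi$ allows thin downward spikes, which we cannot rule out.

In this section we construct one well with large slope. Say that $B_x(r)$ is \emph{$(k,\delta)$-split} by a harmonic map $h:B_x(r/\delta)\to\R^k$ if $r\le\delta$ and $h$ is the first component of a pointed $\delta r$-Gromov--Hausdorff approximation onto a ball in some product $\R^k\times Z$ of length spaces. We use three known facts. The first two belong to Cheeger--Colding theory \cite{CC}; see also \cite{KW}.

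\begin{itemize}
\item[(A)] Given $\delta''$, there is $\delta'$ with this property. If $B_y(s)$ is $(k,\delta')$-split by $h$, then there is a set $\mathcal G\subset B_y(s)$, of at least half its volume, such that $B_x(r)$ is $(k,\delta'')$-split by $h$ for all $x\in\mathcal G$ and $r\le2s$. This follows from the integral estimates for $h$ and the maximal function inequality.
\item[(B)] Let $\R^k\times Z$ be a pointed limit of $2n$-dimensional manifolds whose lower Ricci bounds tend to $0$. If $Z$ contains a line, then it splits, and the new coordinate is a locally uniform limit of harmonic functions. If $k=2n$, then $Z$ is a point.
\item[(C)] (\cite[Theorem 1.4]{LS}, rescaled.) Given $\tau$, there is $\delta$ with this property. If $r\le\delta$ and $B_x(r/\delta)$ is $\delta r$-close to a Euclidean ball, then $B_x(10r)$ carries a holomorphic chart $z$, with $z(x)=0$, such that $rz$ is a $\tau r$-Gromov--Hausdorff approximation. Moreover $\omega=dd^c\phi_0$ there, with $\big|\phi_0-r^2|z|^2\big|\le\tau r^2$.
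\end{itemize}

\begin{lma}\label{scales}
For $0\le k<2n$ and $\delta>0$ there are $\delta',c>0$, depending on $n$ and $\delta$, such that the following holds. If $B_y(s)$ is $(k,\delta')$-split by $h$, then there are disjoint balls $B_{y_i}(r_i)\subset B_y(2s)$ with $r_i\le s/100$, each $(k+1,\delta)$-split by a map with first $k$ components $h$, such that
\[
\sum_iV_{y_i}(r_i)\ge cV_y(s),\qquad\sum_ir_i^k\le Cs^k .
\]
\end{lma}

\begin{proof}
For $x\in\mathcal G$, let $l(x)$ be the largest value of $d(x,x')\le2s$ among points $x'$ with $|h(x')-h(x)|\le d(x,x')/2$. It is positive because $dh$ has a kernel. Choose disjoint balls $B_{x_i}(l_i)$, with $x_i\in\mathcal G$ and $l_i=l(x_i)$, whose fivefold enlargements cover $\mathcal G$. For $i\ne j$ we have $l_i+l_j\le d(x_i,x_j)\le2s$, and hence $|h(x_i)-h(x_j)|>(l_i+l_j)/2$. So the balls of radius $l_i/2$ about $h(x_i)$ are disjoint in $\R^k$. This gives $\sum l_i^k\le Cs^k$.

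At scale $l_i$ about $x_i$, the manifold is close to $\R^k\times Z$. By the definition of $l_i$, the factor $Z$ contains a minimizing segment of length $l_i/2$ from its base point. Let $y_i$ correspond to the midpoint of this segment, and let $r_i=\theta l_i$. By (B) and compactness, $B_{y_i}(r_i)$ is $(k+1,\delta)$-split as required, if first $\theta$ and then $\delta''$ are small enough. The volume bound follows from the Bishop--Gromov inequality.
\end{proof}

The next lemma produces $\omega$-psh functions from a bound on the Laplacian alone. It takes the place of a Hessian comparison theorem.

\begin{lma}\label{abp}
If $\Psi$ is a smooth obstacle with $\Delta\Psi\le\beta\le1$, then
\[
\int_{\{P\Psi<\Psi\}}|\Psi|\,dV\le C\beta\int_M|\Psi|\,dV .
\]
\end{lma}

\begin{proof}
Let $u=P\Psi$. By \eqref{conc} with $v=0$, and by Lemma \ref{contact},
\[
\int|\Psi|\MA(0)\le\int|u|\MA(0)\le\int|u|\MA(u)\le(1+C\beta)\int_{\{u=\Psi\}}|\Psi|\MA(0).\qedhere
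\]
\end{proof}

\begin{prop}\label{first}
For each $\eta>0$ there is $c(n,\eta)>0$ such that $M$ has a well with profile $|z|^2$, error $\eta$, level $a\in[-102,-100]$ and slope $\lambda\in[cV_o(1),1]$. Its chart is a chart as in {\rm(C)}, with $B_x(10r)\subset B_o(1)$. Its potential satisfies $|\phi|\le20\lambda$ on $\B$ and $|\phi|\le C$ on $\{|z|<5\}$.
\end{prop}

\begin{proof}
The constants $\tau$, $\delta$, $\beta$ below are chosen in this order, in terms of $n$ and $\eta$. Let $\nu=V_o(1)$.

\emph{Choice of scales.} A small ball about $o$ is trivially split with $k=0$. Apply Lemma \ref{scales} successively for $k=0,\dots,2n-2$, with the splitting parameters fixed in reverse order. At each step keep a ball with $V_{y_i}(r_i)r_i^{-k}\ge cV_y(s)s^{-k}$. Since $k\le2n-2$, the ratio $V_y(s)s^{2-2n}$ drops by a bounded factor at each step. We arrive at a ball $B_y(s)$ that is $(2n-1,\delta')$-split by a map $h$ with $h(y)=0$, and that satisfies $V_y(s)\ge c\nu s^{2n-2}$.

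Apply the lemma once more, with $k=2n-1$. The balls with $r_i\le c'\nu/s$ have total volume at most
\[
C\frac{c'\nu}s\sum r_i^{2n-1}\le Cc'\nu s^{2n-2}.
\]
So for small $c'$, the $(2n,\delta)$-split balls with $sr_i\ge c'\nu$ have total volume at least $cV_y(s)$.

\emph{Choice of a point.} Take a cutoff function $\chi$ as in \cite{CC}, equal to $1$ on $B_y(3s)$ and supported in $B_y(4s)$, with $s|\nabla\chi|+s^2|\Delta\chi|\le C$. The obstacles
\[
\Psi_i^\pm=-\beta s\chi\,(10s\mp h_i),\qquad1\le i\le2n-1,
\]
satisfy $|\Delta\Psi_i^\pm|\le C\beta$ by the Cheng--Yau gradient estimate. By Lemma \ref{abp}, each agrees with its envelope on $B_y(3s)$ outside a set of volume $C\beta V_y(s)$. For small $\beta$ we therefore find a point $x$, lying in one of the balls above, with $P\Psi_i^\pm(x)=\Psi_i^\pm(x)$ for all $i$ and both signs. Let $r$ be the radius of that ball, so that $sr\ge c'\nu$.

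By (B), fact (C) applies at $x$. The image of the chart contains $\{|z|\le5\}$. Since $rz$ and the splitting map are both almost isometries, there is a real orthogonal projection $\ell:\C^n\to\R^{2n-1}$ with $|h-h(x)-r\ell(z)|\le\tau r$, provided $\delta$ is small. After a unitary change of $z$, the $\re z_j$ are linear combinations of the $\ell_i$.

\emph{The well.} If $r>\tau\beta s$, take $u=-102$, $\phi=\phi_0$ and $\lambda=r^2$. This is a well of error $C\tau$, and $\lambda\ge c\nu$.

Now suppose that $r\le\tau\beta s$, and put $\epsilon=\beta sr$. Then $|\phi_0|\le26\tau\epsilon$ on $\{|z|\le5\}$. The $\omega$-psh functions $v_i^\pm=P\Psi_i^\pm-\Psi_i^\pm(x)$ are at most $1$ on $M$ and vanish at $x$. In the chart they satisfy $v_i^\pm\le\pm\epsilon\ell_i+\tau\epsilon$. Hence
\[
\psi_i^\pm=v_i^\pm+\phi_0\mp\epsilon\ell_i-27\tau\epsilon
\]
is psh and nonpositive, with $\psi_i^\pm(0)\ge-53\tau\epsilon$. By the sub-mean value inequality, the sum $\psi$ of all the $\psi_i^\pm$ has $\|\psi\|_{L^1(\B)}\le C\tau\epsilon$.

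For $\xi\in\R^n$ with $|\xi|\le1/(2n)$, the function $\xi\cdot\re z$ is a convex combination of the $\pm\ell_i$. The same combination $v_\xi$ of the $v_i^\pm$ satisfies
\[
\psi\le v_\xi+\phi_0-\epsilon\,\xi\cdot\re z-27\tau\epsilon\le0 .
\]
Let $\gamma=1/(32n)$, and let $v$ be the regularized supremum of $v_\xi-\epsilon|\xi|^2/(8\gamma)$ over these $\xi$. On $\B$,
\[
\max_\xi\Big(\xi\cdot\re z-\frac{|\xi|^2}{8\gamma}\Big)=2\gamma|\re z|^2=\gamma|z|^2+\gamma\re\sum z_j^2 .
\]
So $u=v-102$ is a well of slope $\lambda=\gamma\epsilon\ge c\nu$ and error $C\tau$, for the potential $\phi=\phi_0-\lambda\re\sum z_j^2$. In both cases it remains to take $\tau$ small.
\end{proof}

\section{Wells of arbitrary depth}

We now deepen the well indefinitely while losing only a bounded part of its slope.

\begin{thm}\label{deep}
Under {\rm(H)}, the hypotheses of Theorem \ref{method} hold at some $x\in B_o(1)$, with $K=C(n)$ and $c(n)V_o(1)\le\lambda\le1$.
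\end{thm}

In the lemmas below, $\kappa$ is smaller than a dimensional constant, and
\[
\eta=\kappa^{3n+4},\qquad\delta=\kappa^{5n+5},\qquad T=\log\delta^{-2}.
\]
We consider a well $u$ of slope $\lambda$, level $a\le-100\lambda$ and error $\eta$, with $|\phi|\le40\lambda$. We write $\hat u=u+\phi$.

Take an obstacle $\Psi$ with $\Psi\le a-40\lambda$ on $\B$. Replacing $u$ by $\max(u,a-40\lambda,P\Psi)$ and $\psi$ by $\max(\psi,-100\lambda)$ preserves \eqref{well}. So we may and do assume that
\begin{equation}\label{norm}
u\in\E,\qquad|\hat u-a|+|\psi|\le C\lambda\quad\text{on }\B .
\end{equation}

Put $\lambda'=(1-\kappa)\lambda$, and define $b$ by $b+\lambda'\log4=\lambda q|_{|z|=2}+\kappa\lambda/3$. For both profiles,
\begin{equation}\label{margin}
b+\lambda'\log|z|^2-\lambda q\ \begin{cases}\ \ge\kappa\lambda/3&\text{if }|z|=1\text{ or }|z|=2,\\ \ \le-\kappa\lambda/3&\text{if }|z|=3.\end{cases}
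\end{equation}
Also $0\le b\le4\lambda$, and $b\le C\kappa\lambda$ for the logarithmic profile.

\begin{lma}\label{mass}
$\MA(u)(\{|z|\le3\})\ge(1-C\kappa)\lambda^n$.
\end{lma}

\begin{proof}
The psh function $W=a+b+\lambda'\log^+|z|^2+\psi$ is less than $\hat u$ near $|z|=3$. Its Monge--Amp\`ere measure dominates $(\pi\lambda')^n$ times the invariant probability measure on the unit sphere. On that sphere, $W>\hat u$ wherever $\psi>-\kappa\lambda/3$. The exceptional set has probability at most $C\eta/\kappa$, because the spherical mean of $|\psi|$ is at most its mean over the unit ball. Apply the Bedford--Taylor comparison principle on $\{|z|<3\}$.
\end{proof}

\begin{lma}\label{select}
Let $\varphi\le0$ be psh on $\{|z|<3\}$, with $L^1$ norm at most $\Lambda$. For at least two thirds, in measure, of the points $p$ with $|p|\le\kappa/100$, the supremum $m$ of $\varphi$ on $B=\{|z-p|<4\delta\}$ satisfies
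\[
m\ge-C\Lambda\log(1/\kappa),\qquad\av_B(m-\varphi)\le C\Lambda\delta\kappa^{-2n}.
\]
\end{lma}

\begin{proof}
We use the standard estimates $\int_{|z|<1}e^{-c\varphi/\Lambda}\le C$ and $\int_{|z|<1}|\nabla\varphi|\le C\Lambda$. The first gives $\varphi(p)\ge-C\Lambda\log(1/\kappa)$ for five sixths of the points $p$. By the sub-mean value and Poincar\'e inequalities,
\[
\av_B(m-\varphi)\le C\delta\av_{|z-p|<8\delta}|\nabla\varphi| .
\]
Average this over $p$ and use the second estimate.
\end{proof}

\begin{lma}\label{descent}
For at least two thirds of the points $p$ with $|p|\le\kappa/100$, there is a well in the chart $z'=(z-p)/\delta$ with the same potential $\phi$, logarithmic profile, slope $\lambda''=(1-\kappa)^2\lambda$, error $(\kappa/2)^{3n+4}$, and level $a'\le a$ satisfying
\[
|a'-a+\lambda''T|\le b+C\lambda\kappa\log(1/\kappa).
\]
\end{lma}

\begin{proof}
We want to glue a logarithmic pole into $u$. The spikes of $\psi$ prevent this, so we first construct a global function that is very negative on them.

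Let $\chi$ be a cutoff function, equal to $1$ on $\{|z|\le3\}$ and supported in $\{|z|<7/2\}$. Put $N=\kappa^{-3}$ and $v=P(u+N\chi\psi)$. Then $v\in\E$ and $u-CN\lambda\le v\le u$. By \eqref{conc}, Lemma \ref{contact}(ii) and the Chern--Levine--Nirenberg inequality,
\begin{align*}
\int(u-v)\MA(u)&\le\int(u-v)\MA(v)=N\int\chi|\psi|\MA(v)\\
&\le CN(N\lambda)^n\eta\lambda=C\kappa\lambda^{n+1}.
\end{align*}
By Lemma \ref{mass}, $v\ge u-\lambda$ at some point of $\{|z|\le3\}$. So the nonpositive psh function $\hat v-a-16\lambda$ on $\B$ is at least $-C\lambda$ at that point. Its $L^1$ norm on $\{|z|<3\}$ is therefore at most $C\lambda$. It follows that
\[
\psi'=\kappa(\hat v-a-16\lambda)+(1-\kappa)\psi
\]
is psh and nonpositive, with $L^1$ norm at most $C\kappa\lambda$ there. Choose $p$ by Lemma \ref{select} applied to $\psi'$, and let $m$ be the corresponding supremum. Put
\[
W=a+b+\lambda'\max\big(\log|z-p|^2,\,-T\big)+\psi .
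\]
By \eqref{well} and \eqref{margin}, $W<\hat u$ near $|z|=3$. Near $|z|=2$ we have $W>\hat u$, except where $\psi\le-\kappa\lambda/4$. Define
\[
\tilde u=\begin{cases}W-\phi&\text{on }\{|z|<2\},\\ \max(W,\hat u)-\phi&\text{on }\{2\le|z|<3\},\\ u&\text{elsewhere},\end{cases}
\]
and
\[
u'=\max\big(\kappa v+(1-\kappa)\tilde u,\ a-\lambda(T+41)\big).
\]
The function $\tilde u$ is $\omega$-psh away from the sphere $|z|=2$. Near that sphere its first two formulas differ only where $\psi\le-\kappa\lambda/4$. At such points $v\le u-N\kappa\lambda/4$, so with either formula
\[
\kappa v+(1-\kappa)\tilde u\le a+C\lambda-\frac\lambda{4\kappa}<a-\lambda(T+41).
\]
Hence both formulas define the same $u'$ near the sphere. Thus $u'$ is bounded and $\omega$-psh on $M$. It is nonpositive because $a\le-100\lambda$.

On $\{|z'|<4\}$ we have
\[
\kappa v+(1-\kappa)\tilde u+\phi=a'+\lambda''\log^+|z'|^2+(\psi'-m),
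\]
where $a'=a+16\kappa\lambda+(1-\kappa)b-\lambda''T+m$. Since $m\ge-C\lambda\kappa\log(1/\kappa)\ge-\lambda$, we also have $a-\lambda(T+41)+\phi\le a'$. So $u'$ satisfies \eqref{well} with $\psi'-m$ in place of $\psi$. By Lemma \ref{select} its error is at most $C\kappa^{1-2n}\delta\le(\kappa/2)^{3n+4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deep}]
Fix a small dimensional constant $\kappa_0$, and let $\kappa_j=2^{-j}\kappa_0$, with corresponding $\delta_j$ and $T_j$. Start from the well of Proposition \ref{first} with $\eta=\kappa_0^{3n+4}$, and apply Lemma \ref{descent} repeatedly. We obtain nested chart balls $\B_j$, shrinking to a point $x$, and wells $u_j$ normalized by \eqref{norm}. Their slopes $\lambda_j$ decrease to some $\lambda\ge\lambda_0/2$, so the condition $|\phi|\le40\lambda_j$ persists.

Put $t_j=\sum_{i<j}T_i$, so that $t_j\le C(j+1)^2$. Since $\lambda_i-\lambda\le C\kappa_i$ and $\sum\kappa_iT_i\le C$, the levels satisfy $a_j\ge-\lambda t_j-C$. Let $U_j$ be the closed ball of radius $3$ in the $j$th chart. Then $u_j\ge-\lambda t_j-C$ on $U_j$. Lemma \ref{mass} gives condition (b) of Theorem \ref{method} for large $j$, because $\kappa_jt_j\to0$.

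It remains to compare the first chart $z$ with the metric at $x$. For this we make one more demand on the centers. The function
\[
J=\phi-\log\det(r^{-2}g_{i\bar j})
\]
is psh on $\{|z|<5\}$. The Cheng--Yau estimate gives $g_{i\bar j}\ge c\,r^2\delta_{ij}$ there, so $J\le C$. Bishop's inequality gives $\int_{|z|<1}e^{-J}\le C$. Hence $\|J\|_{L^1(\B_0)}\le C$.

Let $m_j=\sup_{\B_j}J$, and let $\Lambda_j$ be the $L^1$ norm of $J-m_j$ in the $j$th chart. At each step we choose $p$ so that Lemma \ref{select} also holds for $J-m_j$. This is possible because each requirement excludes at most a third of the points. Then $\Lambda_{j+1}\le\Lambda_j/2$ and $m_{j+1}\ge m_j-C\Lambda_j\log(1/\kappa_j)$. Summing gives $J(x)\ge-C$.

Together with the lower bound on the eigenvalues, this yields $g_{i\bar j}(x)\le Cr^2\delta_{ij}$. On $U_j$ we have $|z-z(x)|\le8e^{-t_j/2}$. So $e^{t_j}d_x^2\le C$ on $U_j$ for large $j$, which completes the proof.
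\end{proof}

\section{The volume of compact subvarieties}

The function built in Section 2 carries the concentration property from one point to almost every point. This has the following consequence.

\begin{thm}\label{subvar}
Under the hypotheses of Theorem \ref{method}, for $1\le k\le n$, the union of all compact irreducible $k$-dimensional subvarieties $Y$ with $\int_Y\omega^k<(\pi\lambda)^k$ has measure zero.
\end{thm}

\begin{proof}
Suppose not. The Barlet space of compact $k$-cycles has countably many irreducible components \cite{BM,F}. On each of them the volume is constant, because $\omega$ is closed. So there is a component, of volume $v<(\pi\lambda)^k$, whose universal family has an irreducible component mapping to $M$ with generic rank $n$. Restrict to $n-k$ parameters near a general point. We obtain an open set $U\subset M$ with a holomorphic foliation whose leaves are open subsets of the regular loci of compact irreducible subvarieties $Y$, with $\int_Y\omega^k\le v$.

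Since $f$ is quasi-psh, there is $y\in U$ with $G_\infty(y)>-\infty$. Maximizing $G(y,t)-(t-L)^2/L$ and letting $L\to\infty$, we find $t_j\to\infty$ for which \eqref{full} holds at $y$. Let $u=P\Psi_{y,t_j}$ and $F=e^{t_j}d_y^2-\lambda t_j$. By \eqref{full} and \eqref{dens}, the contact set $\{u=F\}$ fills the ball $\{|\xi|^2<\lambda\}$ up to measure $o(1)$.

In the coordinates $\xi$, the leaves converge to parallel complex $k$-planes, and $\omega_F$ converges to $dd^c|\xi|^2$. By Fubini's theorem we can choose leaves converging to a plane through the origin, on which the contact set fills $\{|\xi|^2<\lambda\}$ up to measure $o(1)$. Let $Y_j$ be the corresponding subvarieties.

We use a theorem of Di Nezza and Trapani \cite{DT}. If $\theta$ is a smooth closed real $(1,1)$-form on a compact K\"ahler manifold, $u$ is $\theta$-psh, $F$ is smooth and $u\le F$, then the Monge--Amp\`ere measures of $u$ and $F$ agree on $\{u=F\}$. Modify $F$ away from the small ball so that it is smooth and still lies above $u$, and apply this on a resolution of $Y_j$. We get
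\[
v\ge\int_{Y_j}\omega^k=\int_{Y_j}\omega_u^k\ge\int_{Y_j\cap\{u=F\}\cap\{|\xi|^2<\lambda\}}\omega_F^k\longrightarrow(\pi\lambda)^k .
\]
This is a contradiction.
\end{proof}

\section{Solution of the Poincar\'e--Lelong inequality}

Theorems \ref{method}, \ref{deep} and \ref{subvar} together give the following result. Its conclusions persist when $\lambda$ is decreased.

\begin{thm}\label{general}
Let $M^n$ be a complete K\"ahler manifold with $\Ric\ge-1$ and at most polynomial volume growth. Then conclusions {\rm(a)} and {\rm(b)} of Theorem \ref{main} hold with $r=1$ and $\lambda=c(n)V_o(1)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{growth}]
If $\Ric\ge0$, then $r^{-2}\omega$ satisfies (H) and has the same Ricci form. Apply Theorem \ref{general} to it and scale back. For the corollary, use radii along which $r^{2-2n}V_o(r)\to\infty$. A countable union of null sets is null.
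\end{proof}

On a closed manifold an inequality of currents can be multiplied by K\"ahler forms. This gives estimates in all degrees.

\begin{cor}
Let $M^n$ be a closed K\"ahler manifold with $\Ric\ge-1$ and diameter at most $D$. There are $c,C>0$, depending only on $n$ and $D$, such that $[\omega]-c\Vol(M)\,c_1(M)$ is pseudoeffective and
\[
\big|c_1(M)^k\cdot[\omega]^{n-k}\big|\le C\Vol(M)^{1-k},\qquad1\le k\le n .
\]
\end{cor}

\begin{proof}
Volume comparison gives $c\Vol(M)\le V_o(1)$ and $\Vol(M)\le C$. So the first claim follows from Theorem \ref{general}, since adding a positive multiple of $[\omega]$ preserves pseudoeffectivity. The form $\alpha=\rho+\omega$ is K\"ahler, and $C\Vol(M)^{-1}[\omega]-[\alpha]$ is pseudoeffective. Intersecting with $\alpha^j\wedge\omega^{n-j-1}$ gives
\[
\int\alpha^{j+1}\wedge\omega^{n-j-1}\le\frac C{\Vol(M)}\int\alpha^j\wedge\omega^{n-j}.
\]
Iterate this, and expand $\rho^k=(\alpha-\omega)^k$.
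\end{proof}

We close with what the method leaves open. The function $f$ depends on the scale $r$, and we have not shown that one can pass to a limit as $r\to\infty$. So Corollary \ref{growth} does not assert that $K_M$ itself is pseudoeffective. Nor have we proved the noncompact analogue of \cite{BDPP,Ou}, which would say that a complete K\"ahler manifold with $\Ric\ge0$ is uniruled whenever the Poincar\'e--Lelong inequality has no solution $f\le0$ for some $\epsilon>0$. By Corollary \ref{growth}, only manifolds with $V_o(r)=O(r^{2n-2})$ remain to be considered for that question.

\begin{thebibliography}{99}
\bibitem{An} G. Antonelli, \emph{Universal volume growth bounds from positive intermediate curvature}, arXiv:2608.14507.
\bibitem{BM} D. Barlet and J. Magn\'usson, \emph{Complex analytic cycles I}, Grundlehren Math. Wiss. 356, Springer, 2019.
\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
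\bibitem{BB} R. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010).
\bibitem{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, \emph{A variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES 117 (2013).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem{CC} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem{D93} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).
\bibitem{Dbook} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, Chapter III.
\bibitem{DT} E. Di Nezza and S. Trapani, \emph{Monge--Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021).
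\bibitem{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Viscosity solutions to degenerate complex Monge--Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011).
\bibitem{F} A. Fujiki, \emph{Countability of the Douady space of a complex space}, Japan. J. Math. 5 (1979).
\bibitem{Ge} J. Ge, \emph{Heat kernel geometry and Gromov's volume growth conjecture}, arXiv:2608.13553.
\bibitem{GW} R. E. Greene and H. Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).
\bibitem{JL} W. Jiang and G. Liu, \emph{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.
\bibitem{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.
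\bibitem{KZ} B. Kong and X. Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.
\bibitem{LS} G. Liu and G. Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal. 32 (2022); arXiv:1804.08567.
\bibitem{LZ} G. Liu and B. Zhu, \emph{Noncompactifiable K\"ahler threefolds with positive Ricci curvature}, arXiv:2611.25716.
\bibitem{MSY} N. Mok, Y.-T. Siu and S.-T. Yau, \emph{The Poincar\'e--Lelong equation on complete K\"ahler manifolds}, Compositio Math. 44 (1981).
\bibitem{NST} L. Ni, Y. Shi and L.-F. Tam, \emph{Poisson equation, Poincar\'e--Lelong equation and curvature decay on complete K\"ahler manifolds}, J. Differential Geom. 57 (2001).
\bibitem{NT03} L. Ni and L.-F. Tam, \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. 64 (2003).
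\bibitem{NT} L. Ni and L.-F. Tam, \emph{Poincar\'e--Lelong equation via the Hodge Laplace heat equation}, Compos. Math. 149 (2013).
\bibitem{Ou} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.
\end{thebibliography}

\end{document}
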